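\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\def\R{\mathbb{R}}
\def\eps{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}
\def\pf{\noindent{\bf Proof.} }
\def\qed{\hfill$\Box$\vskip 2mm}

\begin{document}
\title{The Homothety Conjecture: a Uniform Threshold,\\
Symmetric Bodies and Counterexamples}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The homothety conjecture asks whether a convex body $K$ in $\R^n$ that is
homothetic to one of its convex floating bodies $K_\delta$ must be an
ellipsoid. We prove that this is so whenever $\delta\le\alpha_n|K|$, where
$\alpha_n>0$ depends on the dimension only. The earlier thresholds of Stancu
and of Werner and Ye depended on $K$. Some threshold is needed: we construct
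counterexamples in every dimension $n\ge3$, complementing the known planar
ones. We also prove the conjecture, for all $\delta$, for all symmetric convex
bodies in the plane and for all symmetric bodies of revolution.
\end{abstract}

\section{Introduction}

The convex floating body $K_\delta$ is what remains of a convex body $K$ after
all caps of volume $\delta$ have been removed \cite{SW90}. The floating bodies
of an ellipsoid are smaller copies of it, and the homothety conjecture
\cite{SW94} concerns the converse:

\vskip 2mm
{\it Are ellipsoids the only convex bodies that are homothetic to one of their
floating bodies?}
\vskip 2mm

Sch\"utt and Werner \cite{SW94} gave a positive answer when the homothety
holds, with a common center, along a sequence $\delta_k\to0$. Stancu
\cite{St06,St09} showed that for $K$ of class $C^2_+$ a single
$\delta<\delta(K)$ suffices. Werner and Ye \cite{WY} removed the smoothness
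assumption, estimated $\delta(K)$ for bodies of class $C^3_+$, and settled the
case of the $l_p^n$ balls.

More recently, Alfonseca, Nazarov, Ryabogin, Stancu and Yaskin \cite{ANRSY}
found counterexamples in the plane, for ratios $\delta/|K|$ accumulating at
$1/2$. They also proved the conjecture for symmetric planar bodies that are
sufficiently close to a disk. See \cite{Za} for an account of these results
and for related planar problems.

The threshold $\delta(K)$ of \cite{WY} degenerates as $K$ approaches an
ellipsoid. It therefore does not exclude counterexamples with arbitrarily
small $\delta/|K|$. Our main result does.

\vskip 2mm\noindent{\bf Theorem \ref{general}} {\em For every $n\ge2$ there is
$\alpha_n>0$ with the following property. If $K$ is a convex body in $\R^n$
and $0<\delta\le\alpha_n|K|$, then $K_\delta$ is homothetic to $K$ if and only
if $K$ is an ellipsoid.}
\vskip 2mm

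Nothing is assumed about smoothness, symmetry or the center of homothety. The
restriction on $\delta$ cannot be dropped in any dimension: for $n=2$ this is
shown in \cite{ANRSY}, and for $n\ge3$ we prove

\vskip 2mm\noindent{\bf Theorem \ref{counter}} {\em Let $n\ge3$. Arbitrarily
close to the Euclidean ball there are convex bodies $K$ in $\R^n$ that are not
ellipsoids and satisfy $K_\delta=cK$ for some $0<\delta<|K|/2$ and $0<c<1$.}
\vskip 2mm

For symmetric bodies we remove the closeness assumption of \cite{ANRSY}, and we
also treat a class of bodies in higher dimensions.

\vskip 2mm\noindent{\bf Theorem \ref{symm}} {\em Let $K=-K$ be a convex body
in $\R^n$ and $0<\delta<|K|/2$. Suppose that $n=2$, or that $K$ is invariant
under $O(k)\times O(n-k)$ for some $1\le k\le n-1$. Then $K_\delta$ is
homothetic to $K$ if and only if $K$ is an ellipsoid.}
\vskip 2mm

The case $k=1$ is that of symmetric bodies of revolution. We do not settle the
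conjecture for all symmetric bodies when $n\ge3$; its limiting case
$\delta\to|K|/2$ is the fifth Busemann--Petty problem (see \cite{ANRY}). We do
prove it for symmetric bodies near the ball, in Proposition \ref{local}. Our
constant $\alpha_n$ comes from a compactness argument and is not explicit.

The idea of treating such questions as fixed point problems near the ball, by
means of spherical harmonics, is taken from \cite{ANRY,ANRSY}. For Theorem
\ref{general} the difficulty is that the spectral gap of the linearized
problem tends to zero with $\delta$. We overcome it with two one-sided
inequalities that hold for the nonlinear problem itself.

\vskip 2mm
We write $B$ for the Euclidean unit ball of $\R^n$, $\|\cdot\|$ for the
Euclidean norm, and $|\cdot|$ for volume in the appropriate dimension. The
surface measure, gradient and Laplacian of $S^{n-1}$ are $\sigma$, $\nabla$
and $\Delta$. The support function, radial function, surface area measure,
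outer unit normal and Gauss curvature of $K$ are $h_K$, $\rho_K$, $S_K$, $N_K$
and $\kappa_K$; see \cite{Sch}. Homotheties have positive ratio. The letter
$C$ denotes positive constants that depend on $n$ only.

Section 2 collects facts on floating bodies and on an averaging operator over
spherical caps. Theorem \ref{symm} is proved in Section 3 and Theorem
\ref{general} in Section 4. Section 5 contains the counterexamples.

\section{Floating bodies and spherical caps}

\begin{definition}{\rm\cite{SW90}}\label{def}
For $u\in S^{n-1}$ let $H(u)$ be the number for which the cap
$\{x\in K:\la x,u\ra\ge H(u)\}$ has volume $\delta$. Then
$$K_\delta=\{x\in\R^n:\ \la x,u\ra\le H(u)\ \mbox{ for all } u\in S^{n-1}\}.$$
\end{definition}

For invertible affine maps $A$ we have $(AK)_{|\det A|\delta}=A(K_\delta)$.
This gives the ``if'' parts of Theorems \ref{symm} and \ref{general}. Since
$K_\delta$ lies in the interior of $K$, a homothety from $K$ onto $K_\delta$
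has ratio $c<1$ and its center is interior to $K$. We always take this center
as the origin. If $K$ is symmetric, it is the center of symmetry.

The function $H$ is continuous and $h_{K_\delta}\le H$. By compactness, every
boundary point of $K_\delta$ lies on one of the hyperplanes
$\la x,u\ra=H(u)$. Hence $K_\delta=cK$ implies
\begin{equation}\label{cap}
|\{x\in K:\la x,u\ra\ge c\,h_K(u)\}|\ge\delta,
\end{equation}
with equality if $u$ is the only unit normal at some point of $\partial K$.

\begin{lemma}\label{known}
{\rm (i) \cite{SW94}} $K_\delta$ is strictly convex.

\noindent{\rm (ii) \cite{MR}} If $K=-K$ and $0<\delta<|K|/2$, then
$H=h_{K_\delta}$, and every supporting hyperplane of $K_\delta$ touches it at
the centroid of the intersection of that hyperplane with $K$.
\end{lemma}

For $0<c<1$ and $u\in S^{n-1}$ put
$$D_u=\{\omega\in S^{n-1}:\la\omega,u\ra\ge c\},\quad
v(c)=|B\cap\{x_n\ge c\}|,\quad A_c=|B\cap\{x_n=c\}|.$$
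Thus $B_{v(c)}=cB$. Integration in polar coordinates gives
\begin{equation}\label{cone}
\sigma(D_u)=n\,v(c)+cA_c,\qquad
c^n\int_{D_u}\la\omega,u\ra^{-n}d\sigma(\omega)=cA_c .
\end{equation}
We will use the operator
$$T_cf(u)=\frac1{cA_c}\int_{D_u}f\,d\sigma .$$
Let $P_m$ be the Gegenbauer polynomial of degree $m$ determined by
\begin{equation}\label{ode}
(1-t^2)P_m''-(n+1)tP_m'+\Lambda_mP_m=0,\qquad \Lambda_m=m(m+n),\qquad P_m(1)=1 .
\end{equation}
By the Funk--Hecke theorem \cite{Gr}, $T_c$ multiplies spherical harmonics of
degree $k$ by
$$\lambda_0(c)=1+\frac{n\,v(c)}{cA_c},\qquad
\lambda_k(c)=\frac{P_{k-1}(c)}{c}\quad(k\ge1).$$
In particular $\lambda_1=1/c$ and $\lambda_2=1$. As in Sonin's classical
method \cite{Sz}, we note that (\ref{ode}) implies
\begin{equation}\label{sonin}
G_m=P_m^2+\frac{(1-t^2)P_m'^2}{\Lambda_m}\quad\mbox{satisfies}\quad
G_m'=\frac{2nt}{\Lambda_m}P_m'^2\qquad(m\ge1).
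\end{equation}

\begin{lemma}\label{gap}
If $\eps=1-c$ is small enough in terms of $n$, then
$\eps/C\le\lambda_k-1\le C\eps$ for $k=0,1$, and
$1-\lambda_k\ge\min\{1,\eps k^2\}/C$ for $k\ge3$.
\end{lemma}

\pf The first claim holds because $v(c)$ is comparable to $\eps A_c$. Let
$k\ge3$, $P=P_{k-1}$ and $\Lambda=\Lambda_{k-1}\ge2(n+2)$. We have
$P'(1)=\Lambda/(n+1)$ and $|P''|\le P''(1)\le\Lambda^2/((n+1)(n+3))$ on
$[-1,1]$. Hence $P'\ge\Lambda/(n+2)$ on $[1-1/\Lambda,1]$. If
$\eps\le1/\Lambda$, this gives
$$c-P(c)\ge\eps\Big(\frac{\Lambda}{n+2}-1\Big)\ge\frac{\eps\Lambda}{2(n+2)}.$$
If $\eps>1/\Lambda$, then (\ref{sonin}) gives
$P(c)^2\le G_{k-1}(1-1/\Lambda)\le1-n/(n+2)^2$. So $c-P(c)\ge1/C$ when $\eps$
is small. \qed

The eigenvalue $\lambda_2=1$ reflects linear invariance. We remove it by
passing to the position of minimal mean width \cite{GM}.

\begin{lemma}\label{position}
If $K_j\to B$, there are $A_j\in SL(n)$ such that $A_jK_j\to B$ and
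$h_{A_jK_j}$ has no spherical harmonic component of degree $2$.
\end{lemma}

\pf Let $A_j$ minimize $\int h_{AK_j}d\sigma$ over $SL(n)$. The mean width of
$A_jB$ tends to that of $B$, so $A_jB\to B$ by the equality case of Urysohn's
inequality. Thus $L=A_jK_j\to B$. For $A\in SL(n)$,
$$\int h_{AL}\,d\sigma=\int h_L(u)\|A^{-T}u\|^{-n-1}d\sigma(u).$$
Differentiating at the identity gives $\int h_L(u)\la Mu,u\ra\,d\sigma=0$ for
all traceless $M$. \qed

\section{Homothety conjecture for symmetric $K$}

\begin{theorem}\label{symm}
Let $K=-K$ be a convex body in $\R^n$ and $0<\delta<|K|/2$. Suppose that
$n=2$, or that $K$ is invariant under $O(k)\times O(n-k)$ for some
$1\le k\le n-1$. Then $K_\delta$ is homothetic to $K$ if and only if $K$ is an
ellipsoid.
\end{theorem}

In this section $K=-K$ and $K_\delta=cK$. By Lemma \ref{known}, $K$ is
strictly convex and $H=ch_K$. The planar case needs two lemmas. We parametrize
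$\partial K$ by the polar angle, $\gamma(s)=\rho_K(s)(\cos s,\sin s)$.

\begin{lemma}\label{regular}
Let $n=2$. Then $\gamma$ is of class $C^2$, and there are $C^1$ functions
$b>0$ and $t_\pm$ such that
\begin{equation}\label{chord}
\gamma(t_\pm(s))=c\gamma(s)\pm b(s)\gamma'(s),
\end{equation}
$t_\pm'>0$, $0<t_+-t_-<\pi$ and $t_\pm(s+\pi)=t_\pm(s)+\pi$.
\end{lemma}

\pf We use the classical curvature formula for floating bodies \cite{Le},
which we derive without assuming smoothness. Let $u=(\cos\theta,\sin\theta)$.
The chord of $K$ on the line $\la x,u\ra=t$ has endpoints
$tu+a_\pm(\theta,t)u'$, where $a_+>a_-$ are locally Lipschitz. At
$t=H(\theta)$, Lemma \ref{known} gives $H'=(a_++a_-)/2$. Hence $H'$ and
$\ell=(a_+-a_-)/2$ are Lipschitz in $\theta$. The endpoints are
$p_\pm=Hu+(H'\pm\ell)u'$, and almost everywhere
\begin{equation}\label{ends}
p_\pm'=\mp\ell u+(H+H''\pm\ell')u'\ne0 .
\end{equation}
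So for almost all $\theta$ neither $p_+$ nor $p_-$ is one of the countably
many corners of $K$. Then $p_\pm'$ is parallel to $u+(\partial_ta_\pm)u'$, and
adding the two resulting equations gives
\begin{equation}\label{radius}
H+H''=-\frac\ell2\,\partial_t(a_+-a_-).
\end{equation}
The chord length $w=a_+-a_-$ is even and strictly concave in $t$. Hence
$-\partial_tw\ge(w(\theta,0)-w(\theta,H))/H$, and this bound is positive and
continuous in $\theta$. Thus $H+H''$ is bounded below by a positive constant,
so $K$ has no corners. The right side of (\ref{radius}) is then continuous,
and $\partial K$ is of class $C^2_+$.

Now (\ref{chord}) says that $c\gamma(s)$ is the midpoint of the tangent chord.
The functions $b$ and $t_\pm$ are $C^1$ by the implicit function theorem. The
chord misses the origin, so $t_+-t_-<\pi$. By symmetry
$t_\pm(s+\pi)=t_\pm(s)+\pi$, and $t_\pm'$ never vanishes by (\ref{ends}). \qed

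For a quadratic form $Q$ on $\R^2$ let $F_Q=Q\circ\gamma$. This is a $C^2$
function on the circle $\R/\pi\mathbb{Z}$. By (\ref{chord}),
\begin{equation}\label{delay}
F_Q(t_+(s))-F_Q(t_-(s))=2c\,b(s)\,F_Q'(s).
\end{equation}
Call $F_Q$ {\em unimodal} if the circle splits into two arcs such that $F_Q$
is nondecreasing on one and nonincreasing on the other.

\begin{lemma}\label{morse}
If $F=F_Q$ is unimodal and is constant on no interval, then it has exactly two
critical points, and both are nondegenerate.
\end{lemma}

\pf The function $F$ is strictly monotone on both arcs. Let $F'(s)=0$. By
(\ref{delay}), $F$ takes the same value at $t_-(s)$ and $t_+(s)$, which are
different points of the circle. So they are interior points of different arcs,
and $[t_-(s),t_+(s)]$ is a superlevel set or a sublevel set of $F$.

Superlevel sets are nested, and so are sublevel sets. But $t_-$ and $t_+$ are
strictly increasing, so the arcs $[t_-(s),t_+(s)]$ belonging to different
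points $s$ are never nested. Hence there are at most two critical points,
namely the maximum and the minimum.

It follows that, at a critical point $s$, the numbers $F'(t_+(s))$ and
$F'(t_-(s))$ are nonzero and of opposite signs. Differentiating (\ref{delay}),
we get $2cb\,F''(s)=F'(t_+)t_+'-F'(t_-)t_-'\ne0$. \qed

\noindent{\bf Proof of Theorem \ref{symm} for $n=2$.} Let $\mathcal E$ be the
set of forms $Q$ for which $F_Q$ is constant on some interval. A nonzero form
cannot vanish on an arc of $\partial K$. So the forms that are constant on a
given arc make up a space of dimension at most one. Using intervals with
rational endpoints, we see that $\mathcal E$ is a countable union of such
subspaces of the three-dimensional space of forms. Its complement $\Omega$ is
therefore connected.

The set of $Q\in\Omega$ with $F_Q$ unimodal is closed in $\Omega$. It is open
in $\Omega$ by Lemma \ref{morse}, and it contains $x_1^2$ by strict convexity.
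Hence it is all of $\Omega$. By Lemma \ref{morse} again, $F_Q$ can have a
degenerate critical point only if $Q\in\mathcal E$.

Since $\gamma(s)$ and $\gamma'(s)$ form a basis, there is a unique form $Q_s$
with $F_{Q_s}(s)=1$ and $F_{Q_s}'(s)=F_{Q_s}''(s)=0$. It depends continuously
on $s$ and belongs to $\mathcal E$. So the line $\R Q_s$ moves continuously in
a countable set, and must be a fixed line $\R Q$. Then $F_Q'\equiv0$, and
$\partial K$ is an ellipse. \qed

\noindent{\bf Proof of Theorem \ref{symm} for $n\ge3$.} We may assume
$n-k\ge2$. Write $x=(x',x'')\in\R^k\times\R^{n-k}$ and $N=N_K$. The orbits in
$\partial K$ are parametrized by the profile curve
$\Gamma=\{(\|x'\|,\|x''\|):x\in\partial K\}$. By symmetry and strict
convexity, $N_i>0$ wherever $x_i>0$.

For $0<\theta<\pi/2$ let $u=e_1\cos\theta+e_n\sin\theta$ and $t=ch_K(u)$. Let
$a(\theta)e_1+b(\theta)e_n$ be the point of $\partial K$ with normal $u$. By
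Lemma \ref{known}, $c$ times this point is the centroid of
$\Sigma=\{x\in K:\la x,u\ra=t\}$. Apply the divergence theorem on the cap cut
off by $\Sigma$ to the fields $x_1e_n$ and $x_ne_1$. The functions $x_1N_n$
and $x_nN_1$ are odd in $x_1$ and in $x_n$. Grouping the four points with
coordinates $\pm x_1,\pm x_n$, we obtain
\begin{equation}\label{two}
\int_{W_\theta}x_1N_n=c|\Sigma|\,a(\theta)\sin\theta,\qquad
\int_{W_\theta}x_nN_1=c|\Sigma|\,b(\theta)\cos\theta .
\end{equation}
Here we integrate with respect to surface area over
$$W_\theta=\{x\in\partial K:\
|x_1\cos\theta-x_n\sin\theta|<t<x_1\cos\theta+x_n\sin\theta\},$$
a set on which $x_1,x_n>0$. Both integrands are positive, and $a,b$ are not
both zero. Hence $a,b>0$, and
$r(\theta)=b(\theta)\cos\theta/(a(\theta)\sin\theta)$ is continuous.

Define $\vartheta(x)\in[0,\pi/2]$ by $\cos\vartheta(x)=\|N'(x)\|$, where $N'$
is the $\R^k$ component of $N$. By rotational symmetry,
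$x_nN_1=r(\vartheta(x))\,x_1N_n$ almost everywhere on $W_\theta$. So
(\ref{two}) gives the mean value property
\begin{equation}\label{mean}
r(\theta)=\int r\,d\pi_\theta ,
\end{equation}
where $\pi_\theta$ is the image under $\vartheta$ of the probability measure
on $W_\theta$ with density proportional to $x_1N_n$. We show that $r$ is
constant.

For small $\theta$, the number $t$ is close to $ch_K(e_1)$ and
$W_\theta=\{x\in\partial K:|x_1\cos\theta-t|<x_n\sin\theta\}$. Thus $W_\theta$
lies in a slab of width $O(\theta)$ orthogonal to $e_1$. For a small fixed
$\beta>0$, it contains all boundary points with $x_n\ge\beta$ in a thinner
slab, of width comparable to $\theta$. The sections of $K$ in these slabs
contain balls of a fixed radius centered on the $x_1$-axis. By the coarea
formula, both $W_\theta$ and $W_\theta\cap\{x_n\ge\beta\}$ have area
comparable to $\theta$. On the latter set $x_1,x_n,N_1,N_n$ are bounded away
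from zero. So both integrals in (\ref{two}) are comparable to $\theta$, and
$\pi_\theta(J)\ge\beta'>0$ for a fixed compact interval $J\subset(0,\pi/2)$.
Exchanging $x_1$ and $x_n$ gives the corresponding statements near $\pi/2$.

Consequently $r$ is bounded. It attains its supremum $M$: either $\max_Jr=M$,
or (\ref{mean}) gives $r\le M-\beta'(M-\max_Jr)<M$ near both endpoints.

Suppose $r(\theta)=M$, and consider the open subset
$$\Gamma_\theta=\{(y,z)\in\Gamma:\ 0<y\cos\theta<t<y\cos\theta+z\sin\theta\}$$
of $\Gamma$. The orbit of each $(y,z)\in\Gamma_\theta$ meets the open set
$W_\theta$. Indeed, take $x_1=y$ and take $x_n\sin\theta$ slightly larger than
$t-y\cos\theta$, which is possible because $n-k\ge2$. By (\ref{mean}),
$r\circ\vartheta=M$ almost everywhere on $\Gamma_\theta$.

Now $\Gamma_\theta$ contains an arc on which $\vartheta>\theta$, namely the
points with $y$ slightly smaller than $\min\{a(\theta),t/\cos\theta\}$. Hence
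the closed subset $\{r=M\}$ of $(0,\pi/2)$ has no largest element, and so it
accumulates at $\pi/2$. For $\theta$ near $\pi/2$, the set $\Gamma_\theta$
contains the fixed arc $\{y>0,\ z>\frac{1+c}2h_K(e_n)\}$. Therefore
$r\circ\vartheta=M$ almost everywhere on this arc. The same reasoning applies
to the infimum of $r$, so $r\equiv M$.

This means that the normal to $\Gamma$ at $(y,z)$ is parallel to $(y,z/M)$.
Hence $y^2+z^2/M$ is constant on $\Gamma$, and $K$ is an ellipsoid. \qed

\section{Homothety conjecture for arbitrary $K$ and small $\delta$}

\begin{theorem}\label{general}
For every $n\ge2$ there is $\alpha_n>0$ with the following property. If $K$ is
a convex body in $\R^n$ and $0<\delta\le\alpha_n|K|$, then $K_\delta$ is
homothetic to $K$ if and only if $K$ is an ellipsoid.
\end{theorem}

The proof rests on three lemmas. The first is Petty's characterization of
ellipsoids \cite{Pe}, in the form that assumes no regularity.

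\begin{lemma}{\rm\cite{MD}, \cite[Section 10.5]{Sch}}\label{petty}
If $0$ is interior to $K$ and $dS_K=\lambda h_K^{-n-1}d\sigma$ for a constant
$\lambda>0$, then $K$ is an ellipsoid centered at $0$.
\end{lemma}

The second is proved by touching with smooth bodies, as in the theory of
viscosity solutions.

\begin{lemma}\label{limit}
Suppose that $(K_j)_{\delta_j}=c_jK_j$ and $\delta_j/|K_j|\to0$. Then, after
passing to a subsequence and replacing the $K_j$ by linear images, we have
$c_j\to1$, $\delta_j=v(c_j)$ and $K_j\to B$.
\end{lemma}

\pf By John's theorem we may assume that $K_j$ lies between a ball of radius
$1$ and a ball of radius $n$. As $0\in K_j$, we may also assume that $K_j$
converges to a convex body $K\ni0$. Put $h=h_K$. Since $\delta_j\to0$, every
compact subset of the interior of $K$ eventually lies in $(K_j)_{\delta_j}$.
Thus $c_j\to1$. We may assume $\tau_j=\delta_j/v(c_j)\to\tau\in[0,\infty]$.

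Let $L$ be a convex body with $\partial K\cap\partial L=\{x_0\}$, whose
boundary is $C^2_+$ near $x_0$. Let $u_0=N_L(x_0)$. We claim that
\begin{equation}\label{touch}
\tau^2\kappa_L(x_0)\le h(u_0)^{n+1}\ \mbox{ if }K\subset L,\qquad
\tau^2\kappa_L(x_0)\ge h(u_0)^{n+1}\ \mbox{ if }L\subset K .
\end{equation}
Dilate $L$ about a point interior to both bodies. Let $L_j$ be the smallest
dilate containing $K_j$ in the first case, and the largest dilate contained in
$K_j$ in the second. The ratios tend to $1$, and the contact points $x_j$ tend
to $x_0$. The normal $u_j\to u_0$ of $L_j$ at $x_j$ is a normal of $K_j$ at
$x_j$, and in the second case it is the only one. The cap of $L_j$ with
direction $u_j$ and height $(1-c_j)h_{K_j}(u_j)$ has volume
$$v(c_j)\big(h(u_0)^{(n+1)/2}\kappa_L(x_0)^{-1/2}+o(1)\big).$$
By (\ref{cap}) and its equality case, this volume is at least $\delta_j$ in
the first case and at most $\delta_j$ in the second. This proves
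(\ref{touch}).

We now use Aleksandrov's theorem on second differentiability; see
\cite{Sch,Hu}. At almost every $u_0$, the function $h$ has a second order
expansion, with Hessian $R$ on $u_0^\perp$, and $\det R$ is the density of the
absolutely continuous part of $S_K$. Let $x_0$ be the point of $\partial K$
with normal $u_0$. For $s>0$ take an ellipsoid $E$ with normal $u_0$ at $x_0$
whose support function has Hessian $R+sI$ there. Then $h_E>h$ on
$U\setminus\{u_0\}$ for a small closed neighborhood $U$ of $u_0$. Let $L$ be
the intersection of a large ball with the halfspaces $\la x,u\ra\le h_E(u)$,
$u\in U$. It coincides with $E$ near $x_0$, and the first case of
(\ref{touch}) applies. Letting $s\to0$ gives $\tau^2\le h(u_0)^{n+1}\det R$.
Hence $\tau<\infty$ and $h^{n+1}S_K\ge\tau^2\sigma$.

Similarly, $\partial K$ has a second order expansion at almost every point
$x_0$. There we take for $L$ a small cap of a tangent ellipsoid with slightly
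larger second fundamental form. This gives
$h(N_K(x_0))^{n+1}\le\tau^2\kappa_K(x_0)$. Since $\kappa_K$ is the density of
the absolutely continuous part of the Gauss curvature measure, for every Borel
set $U\subset S^{n-1}$ we get
$$\int_Uh^{n+1}dS_K\le\tau^2\int_{N_K^{-1}(U)}\kappa_K\le\tau^2\sigma(U).$$

Therefore $h^{n+1}S_K=\tau^2\sigma$. As $\int h\,dS_K>0$, we have $\tau>0$,
and hence $\int h^{-n-1}d\sigma<\infty$. Since $h$ is Lipschitz, it cannot
vanish. By Lemma \ref{petty}, $K$ is a centered ellipsoid. After one more
linear map, $K=B$ and so $\tau=1$. Finally, dilate $K_j$ by $\tau_j^{-1/n}$.
\qed

The third lemma is the main step. The point is that the neighborhood of $B$ in
it does not shrink as $c\to1$.

\begin{lemma}\label{rigid}
There is $\eta_0=\eta_0(n)>0$ with the following property. Suppose that
$K_{v(c)}=cK$, that $\phi=h_K-1$ has no component of degree $2$, and that
$\|\phi\|_\infty+1-c\le\eta_0$. Then $K=B$.
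\end{lemma}

\pf Put $h=h_K$, $\rho=\rho_K$, $\delta=v(c)$, $\eps=1-c$ and
$\eta=\|\phi\|_\infty+\eps$. Let
$$E=\int\|\nabla\phi\|^2d\sigma,\qquad \nu=T_c\phi-\phi .$$
The point $h(u)u+\nabla\phi(u)$ lies in $K$, so $E\le C\eta$.

\vskip 2mm\noindent
{\em Step 1: $H=ch$, the function $\phi$ is $C^{1,1}$, and
$\Delta\phi\le C\eta/\eps$.}
Since $H\ge ch\ge1-\eta$, the cap of volume $\delta$ in direction $u$ lies
within $C\sqrt\eta$ of $u$. Fix $u$, say $u=e_n$, and put $t_0=H(e_n)$. Let
$f$ be the concave function on $\{y\in\R^{n-1}:\|y\|\le1/2\}$ that describes
the upper boundary of $K$. For $(p,t)$ near $(0,t_0)$, the cap
$\{(y,x_n)\in K:x_n+\la p,y\ra\ge t\}$ has volume
$$V(p,t)=\int(f(y)+\la p,y\ra-t)_+\,dy .$$
This is a convex function. Extend $H$ homogeneously of degree $1$. Then
$V(p,t)\le\delta$ is equivalent to $H(p,1)\le t$, so $H$ is locally convex
away from $0$, and hence convex. Thus $H=h_{K_\delta}=ch$.

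Let $\Sigma=\{f\ge t_0\}$, with centroid $g$. We have
$\max f-t_0=\eps h(e_n)$. Dilating $\Sigma$ about a maximum point of $f$, we
see from concavity that $|\{|f-t_0|\le m\}|\le C|\Sigma|m/\eps$ for small
$m>0$. For small $p$ and $s\ge0$, put $l(y)=\la p,y-g\ra-s$. Both caps lie
over $\|y\|\le C\sqrt\eta$, where $|l|\le m:=C\sqrt\eta\|p\|+s$. Integrating
$$(f-t_0+l)_+\le(f-t_0)_++l\,{\bf 1}_\Sigma+|l|\,{\bf 1}_{\{|f-t_0|\le|l|\}}$$
over this set gives
$V(p,t_0+\la p,g\ra+s)\le\delta-s|\Sigma|+C|\Sigma|m^2/\eps$. For $p$ small
enough, the right side is at most $\delta$ if $s$ is a large multiple of
$\eta\|p\|^2/\eps$. Therefore
$$H(p,1)\le H(0,1)+\la p,g\ra+C\eta\|p\|^2/\eps\qquad\mbox{for small }p .$$
This holds at every $u$. Together with convexity, it proves the claim.

\vskip 2mm\noindent
{\em Step 2: $\nu\ge0$.}
The caps $M=\{x\in K:\la x,u\ra\ge ch(u)\}$ and
$M_0=\{x\in B:\la x,u\ra\ge c\}$ both have volume $\delta$. The measure
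$S_{M_0}$ is $\sigma$ restricted to $D_u$, plus an atom of mass $A_c$ at $-u$.
Minkowski's first inequality gives
$$n\delta\le\int h_M\,dS_{M_0}\le\int_{D_u}h\,d\sigma-cA_ch(u).$$
By (\ref{cone}), this says that $\nu(u)\ge0$.

\vskip 2mm\noindent
{\em Step 3: $\|\nu\|_1\le C\eps E$.}
For almost every $\xi\in S^{n-1}$, the normal at $\rho(\xi)\xi$ is unique. It
is a multiple of $\xi+p$, where $p=p(\xi)\perp\xi$ and $\|p\|\le C\sqrt\eta$.
Put $E'=\int\|p\|^2d\sigma$. The hyperplane $\la x,\xi+p\ra=c\rho(\xi)$ cuts
off volume $\delta$. Compute this volume in polar coordinates, keep only the
directions in $D_\xi$, and drop the positive part. We get
$$n\delta\ge\int_{D_\xi}\big(\rho(\omega)^n-
c^n\rho(\xi)^n\la\omega,\xi+p\ra^{-n}\big)\,d\sigma(\omega).$$
On $D_\xi$ we have $\la\omega,p\ra^2\le2\eps\|p\|^2$. In the expansion of
$\la\omega,\xi+p\ra^{-n}$, the term linear in $p$ has integral zero. So by
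(\ref{cone}),
$$n\delta\ge\int_{D_\xi}\rho^n\,d\sigma-cA_c\rho(\xi)^n-C\eps A_c\|p(\xi)\|^2 .$$
Integrate over $\xi$, and use (\ref{cone}) and $n\delta\ge\eps A_c$. This
yields
\begin{equation}\label{rho}
n\int(\rho-1)\,d\sigma\le\int(\rho^n-1)\,d\sigma\le CE'.
\end{equation}

Next we compare $h$ and $\rho$. The point $h(\xi)\xi+\nabla\phi(\xi)$ of $K$
lies in the halfspace $\la x,\xi+p\ra\le\rho(\xi)$. Hence
$0\le h-\rho\le\|\nabla\phi\|\,\|p\|$. The Aleksandrov--Fenchel inequality
between surface area and mean width, followed by Jensen's inequality, gives
$$\int\rho^{n-1}\sqrt{1+\|p\|^2}\,d\sigma=|\partial K|\le\int h^{n-1}d\sigma .$$
It follows that $E'\le C\int(h-\rho)\,d\sigma\le C\sqrt{EE'}$. So $E'\le CE$
and $\int(h-\rho)\,d\sigma\le CE$. With (\ref{rho}) we get
$\int\phi\,d\sigma\le CE$. By Step 2 and Lemma \ref{gap},
$$\|\nu\|_1=\int\nu\,d\sigma=(\lambda_0-1)\int\phi\,d\sigma\le C\eps E .$$

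\noindent
{\em Step 4: conclusion.}
Expand $\phi=\sum\phi_k$ in spherical harmonics, and let $\mu_k=k(k+n-2)$. The
components of $\nu$ are $(\lambda_k-1)\phi_k$. By Lemma \ref{gap} and Step 3,
\begin{equation}\label{low}
\|\phi_0\|_2+\|\phi_1\|_2\le C\|\nu\|_1/\eps\le CE .
\end{equation}
For $k\ge3$, Lemma \ref{gap} gives $\mu_k\le C(1-\lambda_k)(\mu_k+1/\eps)$.
By Parseval's identity and Steps 1--3,
$$\sum_{k\ge0}(1-\lambda_k)\Big(\mu_k+\frac1\eps\Big)\|\phi_k\|_2^2
=\int\nu\Big(\Delta\phi-\frac\phi\eps\Big)d\sigma
\le\frac{C\eta}\eps\|\nu\|_1\le C\eta E .$$
The terms with $k=0,1$ are $O(E^2)$ by (\ref{low}), and $\phi_2=0$. Hence
$$E=\sum_k\mu_k\|\phi_k\|_2^2\le C\eta E+CE^2\le C\eta E .$$
If $\eta_0$ is small, then $E=0$, and $\phi=0$ by (\ref{low}). \qed

\noindent{\bf Proof of Theorem \ref{general}.} If the theorem fails, there are
convex bodies $K_j$, none an ellipsoid, with $(K_j)_{\delta_j}=c_jK_j$ and
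$\delta_j/|K_j|\to0$. By Lemmas \ref{limit} and \ref{position}, we may assume
that $K_j\to B$, $c_j\to1$, $\delta_j=v(c_j)$, and that $h_{K_j}$ has no
component of degree $2$. Lemma \ref{rigid} then gives $K_j=B$ for large $j$, a
contradiction. \qed

\section{Counterexamples above the threshold}

\begin{theorem}\label{counter}
Let $n\ge3$. Arbitrarily close to the Euclidean ball there are convex bodies
$K$ in $\R^n$ that are not ellipsoids and satisfy $K_\delta=cK$ for some
$0<\delta<|K|/2$ and $0<c<1$.
\end{theorem}

We use Krasnosel'skii's degree argument for bifurcation (see \cite{De}).
Definition \ref{def} makes sense for star bodies, and it always produces a
convex set. For small $\psi\in C(S^{n-1})$, let $L$ be the star body with
radial function $1+\psi$, and put
$$\Psi(c,\psi)=c^{-1}\rho_{L_{v(c)}}-1 .$$
If $\Psi(c,\psi)=\psi$, then $L_{v(c)}=cL$, so $L$ is automatically convex.

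\begin{lemma}\label{linear}
Let $c$ range over a compact subinterval of $(0,1)$, and let $\psi$ range over
a small ball about $0$ in $C(S^{n-1})$. Then $\Psi$ is continuous and has
relatively compact range. If $H$ is the function of Definition \ref{def} for
$L$ and $\delta=v(c)$, then, uniformly,
$$H/c-1=T_c\psi+O(\|\psi\|_\infty^2),\qquad
\Psi(c,\psi)=T_c\psi+O(\|\psi\|_\infty^2).$$
\end{lemma}

\pf Let $r=\|\psi\|_\infty$. Comparison with the balls $(1\pm r)B$ gives
$H=c+O(r)$. We have
$$n\,v(c)=\int_{\la\omega,u\ra>0}
\big((1+\psi(\omega))^n-H(u)^n\la\omega,u\ra^{-n}\big)_+d\sigma(\omega).$$
The set where the bracket is positive differs from $D_u$ by a set of measure
$O(r)$, on which the bracket is $O(r)$. So up to $O(r^2)$ we may integrate the
bracket itself over $D_u$. By (\ref{cone}), this gives the first formula. Next,
$$1+\Psi(c,\psi)(\xi)=\inf_{\la u,\xi\ra>0}\frac{H(u)}{c\la u,\xi\ra}.$$
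The function $T_c\psi$ has Lipschitz constant $O(r)$, and
$1/\la u,\xi\ra\ge1+\|u-\xi\|^2/2$. Hence the infimum is within $O(r^2)$ of
the value at $u=\xi$, which is the second formula.

The function $H$ depends continuously on $(c,\psi)$, and therefore so does
$\Psi$. Finally, the functions $1+\Psi$ are radial functions of convex bodies
between $B/2$ and $2B$, so they are uniformly Lipschitz. \qed

Let $\mathcal G$ be the symmetry group of a regular simplex centered at $0$.
Its invariant polynomials are freely generated by polynomials of degrees
$2,3,\dots,n+1$. So the dimension $d_k$ of the space of invariant spherical
harmonics of degree $k$ is the number of partitions of $k$ into parts from
$\{3,\dots,n+1\}$. In particular $d_0=1$ and $d_1=d_2=0$. Put $q=4$ if $n\ge4$
and $q=8$ if $n=3$. Then $d_{q+1}=1$, and $d_5=0$ if $n=3$. Let $a=P_q(0)$.
Thus $a=3/((n+1)(n+3))$ if $n\ge4$, and $a=7/128$ if $n=3$.

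\begin{lemma}\label{cross}
Let $c_0=4a/5$ and $c_1=5a/4$. Then
$\lambda_{q+1}(c_0)>1>\lambda_{q+1}(c_1)$. For every other $k\ge1$ with
$d_k>0$, both $\lambda_k(c_0)$ and $\lambda_k(c_1)$ are less than $1$.
\end{lemma}

\pf Let $0<t\le c_1$. One checks that $(n+1)a^2<1/25$ and $\Lambda_qa^2<1/3$.
The first inequality gives $(1-t^2)^{(n+1)/2}\ge31/32$. By (\ref{sonin}), the
function $(1-t^2)^nG_m$ is nonincreasing on $[0,1]$. Therefore
$$|P_m(t)|\le\tfrac{32}{31}|P_m(0)|\quad(m\mbox{ even}),\qquad
|P_m(t)|\le\tfrac{32}{31}|P_m'(0)|\,t\quad(m\mbox{ odd}).$$
We also have the standard recursions
$$P_{m+2}(0)=-\frac{m+1}{m+n+1}P_m(0)\quad(m\mbox{ even}),\qquad
P_{m+2}'(0)=-\frac{m+2}{m+n}P_m'(0)\quad(m\mbox{ odd}).$$
They show that $|P_m'(0)|\le3/4$ for odd $m\ge3$, and that $|P_m(0)|\le3a/4$
for even $m>q$. For all these $m$, we get $P_m(t)<t$ at $t=c_0$ and $t=c_1$.
Moreover $P_q(c_1)\le32a/31<c_1$.

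Let $2\le m\le q$ be even. By (\ref{ode}), the nonzero terms of the polynomial
$P_m(t)$ alternate in sign, and successive terms have ratio at most
$\Lambda_mt^2/2<1$ in absolute value. Hence
$P_m(t)/P_m(0)\ge1-\Lambda_mt^2/2>0$. For $m=q$ this gives $P_q(c_0)>c_0$. The
remaining cases are $m=2$, and $m=6$ when $n=3$. There $P_m(0)<0$, so
$P_m(t)<0$. \qed

\noindent{\bf Proof of Theorem \ref{counter}.} Let $X$ be the space of
$\mathcal G$-invariant continuous functions on $S^{n-1}$. It is preserved by
$\Psi(c,\cdot)$ and by the compact operator $T_c$. By Lemma \ref{cross}, $1$
is not an eigenvalue of $T_{c_0}$ or $T_{c_1}$ on $X$. Counted with
multiplicity, $T_{c_0}$ has two eigenvalues greater than $1$, namely
$\lambda_0$ and $\lambda_{q+1}$, while $T_{c_1}$ has only $\lambda_0$. All
eigenvalues are semisimple, as $T_c$ is self-adjoint on $L^2$.

Let $r>0$ be small. By Lemma \ref{linear} and the Leray--Schauder index
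formula \cite{De}, the degree of $\mathrm{Id}-\Psi(c,\cdot)$ on the ball
$\{\|\psi\|_\infty<r\}$ of $X$ is $+1$ for $c=c_0$ and $-1$ for $c=c_1$. By
homotopy invariance, there are $c\in(c_0,c_1)$ and $\psi\in X$ with
$\|\psi\|_\infty=r$ and $\Psi(c,\psi)=\psi$.

The body $K$ with radial function $1+\psi$ is convex and satisfies
$K_{v(c)}=cK$. Also $v(c)<|K|/2$ if $r$ is small. A $\mathcal G$-invariant
ellipsoid is a ball $sB$, and $(sB)_{v(c)}=csB$ only for $s=1$. Since
$\psi\ne0$, the body $K$ is not an ellipsoid. \qed

For small $r$ these counterexamples are not symmetric. This follows from our
last result, whose planar case is in \cite{ANRSY}.

\begin{proposition}\label{local}
Let $n\ge2$ and $0<\alpha<1/2$. There is $\eta=\eta(n,\alpha)>0$ with the
following property. If $K=-K$, $B\subset K\subset(1+\eta)B$, and $K_\delta$ is
homothetic to $K$ for some $0<\delta\le\alpha|K|$, then $K$ is an ellipsoid.
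\end{proposition}

\pf Otherwise there are symmetric counterexamples $K_j\to B$ with
$(K_j)_{\delta_j}=c_jK_j$. By Theorem \ref{general},
$\alpha_n\le\delta_j/|K_j|\le\alpha$. So we may assume that
$c_j\to c\in(0,1)$ and $\delta_j\to v(c)$. After dilating and applying Lemma
\ref{position}, we have $\delta_j=v(c_j)$, and $h_{K_j}$ has no component of
degree $2$.

Put $\psi_j=\rho_{K_j}-1$ and $r_j=\|\psi_j\|_\infty>0$. By Lemmas \ref{known}
and \ref{linear}, both $\psi_j$ and $h_{K_j}-1$ are equal to
$T_{c_j}\psi_j+O(r_j^2)$. The functions $T_{c_j}\psi_j/r_j$ are uniformly
Lipschitz. Hence a subsequence of $\psi_j/r_j$ converges uniformly to an even
function $\psi\ne0$, which satisfies $T_c\psi=\psi$ and has no component of
degree $2$.

This is impossible. Indeed $\lambda_0>1$, and for $i\ge1$ we have
$\lambda_{2i+2}(c)=J(2c^2-1)/J(1)$, where $J$ is the Jacobi polynomial of
degree $i$ with parameters $((n-1)/2,1/2)$. On $(-1,1)$ one has $|J|<J(1)$;
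see \cite[Theorem 4.1 and Section 7.32]{Sz}. \qed

\begin{thebibliography}{99}\small
\bibitem{ANRSY} M. A. Alfonseca, F. Nazarov, D. Ryabogin, A. Stancu and
V. Yaskin, {\em Two results on the homothety conjecture for convex bodies of
flotation on the plane}, Rev. Un. Mat. Argentina (2025).
\bibitem{ANRY} M. A. Alfonseca, F. Nazarov, D. Ryabogin and V. Yaskin, {\em A
solution to the fifth and the eighth Busemann--Petty problems in a small
neighborhood of the Euclidean ball}, Adv. Math. 390 (2021).
\bibitem{De} K. Deimling, {\em Nonlinear Functional Analysis}, Springer, 1985.
\bibitem{GM} A. Giannopoulos and V. Milman, {\em Extremal problems and
isotropic positions of convex bodies}, Israel J. Math. 117 (2000), 29--60.
\bibitem{Gr} H. Groemer, {\em Geometric Applications of Fourier Series and
Spherical Harmonics}, Cambridge University Press, 1996.
\bibitem{Hu} D. Hug, {\em Absolute continuity for curvature measures of convex
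sets I}, Math. Nachr. 195 (1998), 139--158.
\bibitem{Le} K. Leichtweiss, {\em \"Uber eine Formel Blaschkes zur
Affinoberfl\"ache}, Studia Sci. Math. Hungar. 21 (1986), 453--474.
\bibitem{MD} M. Marini and G. De Philippis, {\em A note on Petty's theorem},
Kodai Math. J. 37 (2014), 586--594.
\bibitem{MR} M. Meyer and S. Reisner, {\em A geometric property of the
boundary of symmetric convex bodies and convexity of flotation surfaces},
Geom. Dedicata 37 (1991), 327--337.
\bibitem{Pe} C. M. Petty, {\em Affine isoperimetric problems}, Ann. New York
Acad. Sci. 440 (1985), 113--127.
\bibitem{Sch} R. Schneider, {\em Convex Bodies: The Brunn--Minkowski Theory},
2nd ed., Cambridge University Press, 2014.
\bibitem{SW90} C. Sch\"utt and E. Werner, {\em The convex floating body},
Math. Scand. 66 (1990), 275--290.
\bibitem{SW94} C. Sch\"utt and E. Werner, {\em Homothetic floating bodies},
Geom. Dedicata 49 (1994), 335--348.
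\bibitem{St06} A. Stancu, {\em The floating body problem}, Bull. London Math.
Soc. 38 (2006), 839--846.
\bibitem{St09} A. Stancu, {\em Two volume product inequalities and their
applications}, Canad. Math. Bull. 52 (2009), 464--472.
\bibitem{Sz} G. Szeg\H{o}, {\em Orthogonal Polynomials}, 4th ed., Amer. Math.
Soc., 1975.
\bibitem{WY} E. Werner and D. Ye, {\em On the homothety conjecture}, Indiana
Univ. Math. J. 60 (2011), 1--20; arXiv:0911.0642.
\bibitem{Za} B. Zawalski, {\em On the homothety conjecture for the body of
flotation and the body of buoyancy on a plane}, arXiv:2507.11850.
\end{thebibliography}
\end{document}
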